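\documentclass[11pt,a4paper]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\ot}{\otimes}
\newcommand{\lad}{\triangleright}
\newcommand{\rad}{\triangleleft}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cH}{\mathcal{H}}
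\newcommand{\bP}{\bar\Phi}

\title{Quotients of quasi-Hopf algebra extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{quasi-Hopf algebra, normal Hopf subalgebra, normal Hopf ideal, faithful flatness, retraction}

\begin{document}

\begin{abstract}
Let $A$ be any normal quasi-Hopf subalgebra of a quasi-Hopf algebra $H$. We parametrize the quasi-Hopf ideals of $H$ by a Hopf ideal of $H/A^+H$, an invariant ideal of $A$, and a retraction. Calder\'on and Galindo obtained such a parametrization when $H\to H/A^+H$ is a cocentral map onto a group algebra, and we remove both restrictions. The proof rests on two structure theorems, which appear to be new already for Hopf algebras: $H$ is projective and faithfully flat over every normal quasi-Hopf subalgebra, and normal quasi-Hopf subalgebras correspond bijectively to normal quasi-Hopf ideals. For cocentral extensions, the ideals with prescribed first two invariants form a torsor under a group of equivariant central characters, provided one exists. No finiteness or flatness hypothesis is made, and the antipode need not be bijective.
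\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

Let $H$ be a quasi-Hopf algebra over a field $\kk$, and let $A\subseteq H$ be a quasi-Hopf subalgebra that is \emph{normal}, that is, stable under both adjoint actions (Definition~\ref{def:Normal}). Then $Q=H/A^+H$ is a Hopf algebra, with projection $\pi\colon H\to Q$. We determine all quasi-Hopf ideals of $H$ in terms of this extension, with no further condition on $H$, $A$ or $Q$.

Calder\'on and Galindo solved this problem when $H$ is faithfully graded by a group $G$ and $A=H_e$, so that $Q=\kk[G]$ and $\pi$ is cocentral. They parametrize the ideals by a normal subgroup $N\unlhd G$, an invariant ideal $J\subseteq H_e$, and a retraction onto $H_e/J$~\cite[Thm.~5.26]{CG26}. Their decisive step~\cite[Thm.~5.16]{CG26} shows, by reducing supports in $G$, that the extension remains exact in every quotient of $H$. For general $Q$ this step meets two old difficulties of Hopf algebra theory. One must recover a normal subalgebra from the associated quotient, and a normal ideal from its coinvariants. The standard results achieve this under faithful flatness and faithful coflatness hypotheses~\cite{Tak79,Sch93,Tak94}. We prove that these hypotheses always hold.

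Our first main result, Theorem~\ref{thm:A}, says that $H$ is a projective generator, and so is faithfully flat, as a left and as a right module over every normal quasi-Hopf subalgebra. The proof is carried out one simple Hopf bimodule at a time. Normality allows us to compare such a bimodule with a bimodule generated by finitely many centralizing elements, and for the latter a form of Cramer's rule holds over any algebra (Lemma~\ref{lem:Cramer}).

Our second main result, Theorem~\ref{thm:B}, says that
\[
A\longmapsto A^+H
\qquad\text{and}\qquad
\fk\longmapsto H^{\co H/\fk}
\]
are inverse bijections between all normal quasi-Hopf subalgebras and all normal quasi-Hopf ideals. The additional ingredient is a Clifford-type argument for comodules (Proposition~\ref{prop:Trivial}). In particular, every normal quantum subgroup in the sense of Parshall and Wang belongs to an exact sequence. This was left open in~\cite[\S1.6]{PW91}; see the discussion in~\cite[\S1]{Wan13}.

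The classification follows from these two theorems. A quasi-Hopf ideal $I\subseteq H$ gives a Hopf ideal $\fn=\pi(I)$ of $Q$ and an invariant ideal $J=I\cap A$ of $A$. To each pair $(\fn,J)$ we attach an explicit quasi-Hopf algebra $W_{\fn,J}$ with a morphism $A/J\to W_{\fn,J}$. Our third main result, Theorem~\ref{thm:C}, identifies the quasi-Hopf ideals of $H$ with the triples $(\fn,J,\tau)$ in which $\tau\colon W_{\fn,J}\to A/J$ is a retraction with invariant kernel. For gradings this is the theorem of Calder\'on and Galindo. In general $W_{\fn,J}$ is formed inside a normalizer, which is invisible in the graded case but cannot be omitted (Example~\ref{ex:Normalizer}). Their splitting and torsor theorems~\cite[Cor.~5.23, Thm.~6.9]{CG26} extend to all cocentral extensions (Theorem~\ref{thm:Char}), and the splitting as an algebra extends to all extensions (Proposition~\ref{prop:Split}).

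For Hopf algebras, Theorems~\ref{thm:A} and~\ref{thm:B} have many predecessors. Faithful flatness and the correspondence are known when $H$ is commutative~\cite{Tak72}, is finite-dimensional~\cite{NZ89}, or has cocommutative coradical~\cite{Mas91}, and for compact quantum groups~\cite{Chi14,Wan13}. Schneider proved freeness over finite-dimensional normal Hopf subalgebras, and faithful flatness of Noetherian Hopf algebras over central ones~\cite{Sch93}. The Hopf center and cocenter are treated in~\cite{CK15}, and further classes of subalgebras in~\cite{Skr25}. Without normality flatness can fail~\cite{Scha00}, even when all antipodes are bijective~\cite{Skr25}. To our knowledge neither theorem was known for arbitrary Hopf algebras, even with bijective antipode. Quotients of particular extensions are described in~\cite{AG09,Bic15}, and a categorical counterpart of the graded classification is given in~\cite{GJ25}.

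Section~\ref{sec:Prelim} collects the tools. Sections~\ref{sec:Proj} and~\ref{sec:Ideals} prove the two structure theorems, and Section~\ref{sec:Class} deduces the classification. Section~\ref{sec:Char} treats splittings and characters, and Section~\ref{sec:Apps} gives special cases.

\section{Preliminaries and notation}\label{sec:Prelim}

Unadorned tensor products are over $\kk$, and summation signs are suppressed in tensor components. Our conventions are those of~\cite[\S2.1]{CG26}; see also~\cite{D89,BCPV19}.

\subsection{Quasi-Hopf algebras}

We write $\Delta(h)=h_1\ot h_2$ and $(\Delta\ot\id)\Delta(h)=h_{11}\ot h_{12}\ot h_2$. The reassociator is $\Phi=\Phi^1\ot\Phi^2\ot\Phi^3$, with inverse $\bP^1\ot\bP^2\ot\bP^3$. Besides the counit axioms we have
\begin{gather}
(1\ot\Phi)(\id\ot\Delta\ot\id)(\Phi)(\Phi\ot1)=(\id\ot\id\ot\Delta)(\Phi)(\Delta\ot\id\ot\id)(\Phi),\label{eq:Pent}\\
\Phi\,(h_{11}\ot h_{12}\ot h_2)=(h_1\ot h_{21}\ot h_{22})\,\Phi,\label{eq:Coass}\\
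S(h_1)\alpha h_2=\varepsilon(h)\alpha,\qquad h_1\beta S(h_2)=\varepsilon(h)\beta,\label{eq:Ant}\\
\Phi^1\beta S(\Phi^2)\alpha\Phi^3=1=S(\bP^1)\alpha\bP^2\beta S(\bP^3),\label{eq:Norm}
\end{gather}
and we normalize $\varepsilon(\alpha)=\varepsilon(\beta)=1$. Morphisms preserve all of this structure. A \emph{quasi-Hopf ideal} is an ideal $I$ with $\Delta(I)\subseteq I\ot H+H\ot I$, $\varepsilon(I)=0$ and $S(I)\subseteq I$. A \emph{quasi-Hopf subalgebra} is a subalgebra $A$ with $\Delta(A)\subseteq A\ot A$, $S(A)\subseteq A$, $\alpha,\beta\in A$ and $\Phi^{\pm1}\in A^{\ot3}$. We put $A^+=A\cap\ker\varepsilon$. By~\eqref{eq:Norm},
\begin{equation}\label{eq:Full}
A\beta A=A=AS(\alpha)A.
\end{equation}
The Drinfeld twist $\mathfrak f$ is a counital invertible element of $H\ot H$ such that
\begin{equation}\label{eq:Twist}
\mathfrak f\,\Delta(S(h))\,\mathfrak f^{-1}=S(h_2)\ot S(h_1).
\end{equation}
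Its explicit formula~\cite[\S3.2]{BCPV19} gives $\mathfrak f^{\pm1}\in A\ot A$ for every quasi-Hopf subalgebra $A$.

Reversing both the product and the coproduct gives a quasi-Hopf algebra with the same antipode, with reassociator $\Phi^3\ot\Phi^2\ot\Phi^1$, and with $\alpha$ and $\beta$ interchanged. The \emph{mirror image} of a statement is the result of applying it to this algebra.

Put $p=\bP^1\ot\bP^2\beta S(\bP^3)$ and $u=\Phi^1\ot S(\Phi^2)\alpha\Phi^3$. The following identities are standard~\cite{D89,HN99}. We recall the proof to show that $S^{-1}$ is not needed.

\begin{lemma}
For every $h\in H$,
\begin{gather}
\Delta(h_1)\,p\,(1\ot S(h_2))=p\,(h\ot1),\qquad u^1h_{11}\ot S(h_{12})u^2h_2=hu^1\ot u^2,\label{eq:P1}\\
\Delta(u^1)\,p\,(1\ot u^2)=1\ot1,\qquad u^1p^1_1\ot S(p^1_2)u^2p^2=1\ot1.\label{eq:P2}
\end{gather}
\end{lemma}

\begin{proof}
The identities~\eqref{eq:P1} follow from~\eqref{eq:Coass} and~\eqref{eq:Ant}. The first expression in~\eqref{eq:P2} is the image under $a\ot b\ot c\ot d\mapsto a\ot b\beta S(c)\alpha d$ of
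\[
(\Delta\ot\id\ot\id)(\Phi)(\Phi^{-1}\ot1)=(\id\ot\id\ot\Delta)(\Phi^{-1})(1\ot\Phi)(\id\ot\Delta\ot\id)(\Phi).
\]
The second is the image under $a\ot b\ot c\ot d\mapsto a\ot S(b)\alpha c\beta S(d)$ of
\[
(\Phi\ot1)(\Delta\ot\id\ot\id)(\Phi^{-1})=(\id\ot\Delta\ot\id)(\Phi^{-1})(1\ot\Phi^{-1})(\id\ot\id\ot\Delta)(\Phi).
\]
Both equalities are forms of~\eqref{eq:Pent}. On each right-hand side the outer factors disappear by~\eqref{eq:Ant}, and~\eqref{eq:Norm} applies to the middle one.
\end{proof}

\subsection{Relative Hopf bimodules}

Fix a quasi-Hopf subalgebra $A\subseteq H$. Following~\cite{HN99,Scha04}, let $\cH$ be the category of $A$-bimodules $M$ with a counital map $\delta\colon M\to M\ot H$, $\delta(m)=m_0\ot m_1$, such that
\[
\delta(amb)=\Delta(a)\delta(m)\Delta(b),\qquad
\Phi\cdot(\delta\ot\id)\delta(m)=(\id\ot\Delta)\delta(m)\cdot\Phi.
\]
Morphisms are the bimodule maps commuting with $\delta$. Kernels, quotients and sums are computed in vector spaces, and the usual facts on simple and semisimple modules apply. Both $A$ and $H$ are objects, with $\delta=\Delta$. For a vector space $V$, the object $V\ot M$ is a direct sum of copies of $M$.

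\begin{lemma}\label{lem:Gamma}
Let $M\in\cH$. Then:
\begin{enumerate}
\item The map $\Gamma(m\ot h)=\delta(m)\,p\,(1\ot h)$ is a bijection of $M\ot H$, with inverse $\Gamma^{-1}(m\ot h)=u^1m_0\ot S(m_1)u^2h$. For $a\in A$, $k\in H$ and $z\in A\ot H$,
\begin{gather}
\Gamma(m\ot h)(a\ot k)=\Gamma(ma_1\ot S(a_2)hk),\label{eq:G1}\\
\Gamma^{-1}(\delta(m)z)=(m\ot1)\,\Gamma^{-1}(z).\label{eq:G2}
\end{gather}
\item Let $A$ act on the left of $A\ot H$ through $\Delta$. Then $m\ot z\mapsto\delta(m)z$ is an isomorphism of right $A\ot H$-modules $M\ot_A(A\ot H)\to M\ot H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The identities~\eqref{eq:P1} hold, with the same proof, for $m$ and $\delta$ in place of $h$ and $\Delta$. They give~\eqref{eq:G1} and~\eqref{eq:G2}, and also $\Gamma\Gamma^{-1}(m\ot h)=\Delta(u^1)p(m\ot u^2h)$. By~\eqref{eq:G2}, $\Gamma^{-1}\Gamma(m\ot h)=(m\ot1)\Gamma^{-1}(p)(1\ot h)$. Both expressions equal $m\ot h$ by~\eqref{eq:P2}.

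(ii) By~\eqref{eq:G2} for the object $A$, the map $\Gamma^{-1}$ identifies the given left module $A\ot H$ with the free module on the vector space $H$. By~\eqref{eq:G2} for $M$, the map in question then becomes $\Gamma$.
\end{proof}

A right $A$-linear map has \emph{finite rank} if it factors through a finitely generated free right $A$-module. The next lemma adapts a familiar method, in which a property of a Hopf module is measured by a costable ideal; compare~\cite{Skr07}. The use of~\eqref{eq:Full} follows~\cite[Prop.~2.7]{CG26}.

\begin{lemma}\label{lem:Costable}
Let $G,M\in\cH$ and $D=\Hom_\cH(G,M)$. For $t=\sum_if_i\ot a_i\in D\ot A$, let $[t]\colon G\to M$ be the right $A$-linear map $g\mapsto\sum_ia_if_i(g)$. Then:
\begin{enumerate}
\item If $[t]=0$, then $t=0$.
\item If $[t]$ has finite rank for some $t\neq0$, then some nonzero element of $D$ has finite rank.
\item If there is a nonzero right $A$-linear map $G\to A$, then $G\neq GA^+$.
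\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero subobject of $A$ contains an element $a$ with $\varepsilon(a)=1$, by the counit axiom. It then contains $a_1\beta S(a_2)=\beta$, and equals $A$ by~\eqref{eq:Full}. Thus $A$ is simple. A morphism $A\to V\ot A$ sends $1$ to an element $v$ with $(\id\ot\Delta)(v)=v\ot1$, so that $v\in V\ot1$. Hence every subobject of $V\ot A$ is $V_0\ot A$ for a subspace $V_0\subseteq V$.

By Lemma~\ref{lem:Gamma}(ii), each right $A$-linear $\psi\colon G\to A$ induces a right $A\ot H$-linear map $\widehat\psi\colon G\ot H\to A\ot H$ with $\widehat\psi\delta=\Delta\psi$. For $\xi\in H^*$, the map $g\mapsto(\id\ot\xi)\widehat\psi(g\ot1)$ is again right $A$-linear.

Suppose that $[t](g)=\sum_jy_j\psi_j(g)$, a finite sum with $y_j\in M$ and right $A$-linear $\psi_j\colon G\to A$. Then
\[
\sum_i\Delta(a_i)(f_i\ot\id)(z)=\sum_j\delta(y_j)\widehat\psi_j(z)
\]
for $z\in\delta(G)$, and therefore for all $z\in\delta(G)(A\ot H)=G\ot H$. Take $z=g\ot1$ and apply $\id\ot\xi$. We find that $\bigl[\sum_if_i\ot(\id\ot\xi)\Delta(a_i)\bigr]$ has finite rank, and that it is zero if the sum over $j$ is empty. Consequently $\{t\mid[t]=0\}$ and $\{t\mid[t]\text{ has finite rank}\}$ are stable under the coaction of $D\ot A$. They are sub-bimodules because $[atb](g)=a[t](bg)$. So each has the form $D_0\ot A$, which proves (i) and (ii).

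For (iii), let $T=\sum_\psi\psi(G)$, a nonzero ideal of $A$. Since $\Delta\psi(g)=\widehat\psi(g_0\ot1)(1\ot g_1)$ lies in $T\ot H$, it is a subobject, and $T=A$. But $G=GA^+$ would give $T\subseteq A^+$.
\end{proof}

\subsection{A Cramer rule for sub-bimodules}

Exterior powers are the classical tool for commutative Hopf algebras. The part of that argument which we need survives over any algebra, provided the relations form a sub-bimodule.

\begin{lemma}\label{lem:Cramer}
Let $T$ be a nonzero algebra, $Y$ a finite-dimensional vector space, and $P\subseteq Y\ot T$ a sub-bimodule for the two multiplications on the factor $T$. Then:
\begin{enumerate}
\item There are $0\neq d\in T$ and a right $T$-linear endomorphism $g$ of $Y\ot T$ such that $g(P)=0$ and $g(v)-dv\in P$ for all $v$.
\item If $\chi\colon T\to\kk$ is an algebra morphism with $(\id\ot\chi)(P)=Y$, then there is $d\in T$ with $\chi(d)\neq0$ and $Y\ot d\subseteq P$.
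\end{enumerate}
\end{lemma}

\begin{proof}
Work in the graded algebra $\bigwedge(Y)\ot T$. Contraction with an element of $Y^*$ is an odd derivation vanishing on $T$. Given $n_1,\dots,n_r\in P$ and a composite $\partial$ of $r$ contractions, put
\[
d=\partial(n_1\cdots n_r),\qquad g(v)=\partial(n_1\cdots n_rv)\quad(v\in Y\ot T).
\]
Expand $g(v)$ by the Leibniz rule. In each nonzero term exactly one of the $r+1$ factors is not contracted. The terms in which this factor is $v$ add up to $dv$, and every other term lies in some $Tn_iT\subseteq P$. Thus $g(v)-dv\in P$.

For (i), take $r\geq0$ maximal with $P^r\neq0$, where $P^0=T$, and choose the $n_i$ and $\partial$ so that $d\neq0$. Then $g(P)=0$ since $P^{r+1}=0$. For (ii), take $r=\dim Y$, let the $n_i$ map to a basis of $Y$, and contract with the dual basis. Then $\chi(d)=\pm1$ and $g=0$.
\end{proof}

\section{Normal subalgebras and projectivity}\label{sec:Proj}

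We prove that normality forces all subquotients of $H$ in $\cH$ to be projective. Write $h\lad a=h_1aS(h_2)$ and $a\rad h=S(h_1)ah_2$ for the adjoint actions, which are mirror images of each other.

\begin{definition}[Normal subalgebra]\label{def:Normal}
A subspace $J\subseteq H$ is \emph{invariant} if $H\lad J\subseteq J$ and $J\rad H\subseteq J$. An invariant quasi-Hopf subalgebra is called \emph{normal}.
\end{definition}

In this section $A\subseteq H$ is normal. The ideals $A$ and $A^+$ of $A$ are invariant, and the image of $A$ in any quotient of $H$ is normal.

\subsection{Consequences of normality}

\begin{lemma}\label{lem:Commute}
If $J$ is an invariant ideal of $A$, then $(A\ot J)\Delta(H)\subseteq\Gamma(H\ot J)$ and $JH=HJ$.
\end{lemma}

\begin{proof}
For $a\in A$ and $b\in J$ we have $\Gamma^{-1}((a\ot b)\Delta(h))=u^1a_1h_{11}\ot S(h_{12})S(a_2)u^2bh_2$. By~\eqref{eq:Coass} this equals
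\[
u^1a_1\bP^1h_1\Phi^1\ot S(\Phi^2)\bigl((S(a_2\bP^2)u^2b\bP^3)\rad h_2\bigr)\Phi^3\in H\ot J.
\]
Since $(\varepsilon\ot\id)\Gamma(h\ot k)=h\beta k$, applying $\varepsilon\ot\id$ to the resulting inclusion gives $JH\subseteq HJ$. The mirror image gives equality.
\end{proof}

In particular $Q=H/A^+H$ is a quotient quasi-Hopf algebra. The projection $\pi$ restricts to $\varepsilon$ on $A$, so $Q$ is a Hopf algebra.

For a subobject $L\subseteq H$ and a finite-dimensional subspace $X\subseteq L$, put
\[
\widetilde L=\Gamma(L\ot A),\qquad F_X=\widetilde L\cap(X\ot H).
\]
Lemma~\ref{lem:Gamma} gives $\widetilde L=\Delta(L)(A\ot A)=\widetilde H\cap(L\ot H)$. By Lemma~\ref{lem:Commute} with $J=A$, this is an $A\ot A$-sub-bimodule of $H\ot H$. For $h\in L$ we then have
\[
(\id\ot\Delta)\Delta(h)=\Phi\,(\Delta(h_1)\ot h_2)\,\Phi^{-1}\in\widetilde L\ot H.
\]
Hence $\widetilde L$ and $F_X$ are subobjects of $L\ot H$, where the first factor is regarded as a mere vector space. The formula for $\Gamma^{-1}$ shows that
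\begin{equation}\label{eq:Bound}
F_X\subseteq\Gamma(Y\ot A)\quad\text{for some finite-dimensional }Y\subseteq L.
\end{equation}
For $b\in A$, define $\phi_b\colon\widetilde L\to L$ by $\phi_b(\Gamma(h\ot a))=hba$.

\begin{lemma}\label{lem:Key}
Let $L\subseteq H$ be a subobject. Then:
\begin{enumerate}
\item If $L$ is generated as an object by finitely many elements, it is a finitely generated right $A$-module.
\item For each finite-dimensional $X\subseteq L$ there are morphisms $f_1,\dots,f_s\colon F_X\to L$ such that $\phi_b|_{F_X}\in\sum_iAf_i$ for every $b\in A$.
\item $\widetilde L=(A\ot A)\Delta(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $X$ so that $F_X$ contains the coproducts of the generators. The subobject $(\varepsilon\ot\id)(F_X)$ of $H$ contains the generators, and lies in $Y\beta A\subseteq L$ by~\eqref{eq:Bound}. So $L=Y\beta A$.

(ii) The formula for $\Gamma^{-1}$ gives $\phi_b(z)=u^1(z^1\lad b)u^2z^2$ for $z=z^1\ot z^2\in\widetilde L$. By normality we may write $u^1(x\lad b)u^2=\sum_j\eta_j(x)a_j$ for $x\in X$, with $\eta_j\in X^*$ and linearly independent $a_j\in A$. Thus $\phi_b=\sum_ja_j(\eta_j\ot\id)$ on $F_X$, and each $\eta_j\ot\id\colon F_X\to H$ is a morphism. As $\phi_b$ has values in $L$, Lemma~\ref{lem:Costable}(i) with $M=H/L$ shows that each $\eta_j\ot\id$ has values in $L$. It remains to take for the $f_i$ a basis of the finite-dimensional space of those morphisms $\eta\ot\id$, $\eta\in X^*$, that send $F_X$ into $L$.

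(iii) We have just shown that $u^1(z^1\lad b)u^2\ot z^2\in A\ot L$ for $z\in\widetilde L$. Apply this to $z=(p^1\ot1)\Delta(h)$ and multiply the first leg on the right by $p^2$. By~\eqref{eq:P2},
\begin{equation}\label{eq:Key}
(h_1\lad b)\ot h_2\in A\ot L\qquad(h\in L,\ b\in A).
\end{equation}
The mirror images of $\Gamma$ and $\Gamma^{-1}$ on $H\ot H$ are
\begin{align*}
\Gamma'(k\ot h)&=\bigl(kS(\bP^1)\alpha\bP^2\ot\bP^3\bigr)\Delta(h),\\
\Gamma'^{-1}(k\ot h)&=k\Phi^1\beta S(\Phi^2)S(h_1)\ot h_2\Phi^3.
\end{align*}
So $\Gamma'^{-1}(\Delta(h)(a\ot b))$ is a sum of terms $h_1cS(h_{21})\ot h_{22}c'$ with $c,c'\in A$. By~\eqref{eq:Coass} such a term equals
\[
\Phi^1\bigl(h_1\lad(\bP^1cS(\bP^2))\bigr)S(\Phi^2)\ot\Phi^3h_2\bP^3c',
\]
which lies in $A\ot L$ for $h\in L$, by~\eqref{eq:Key}. Hence $\widetilde L\subseteq\Gamma'(A\ot L)\subseteq(A\ot A)\Delta(L)\subseteq\widetilde L$.
\end{proof}

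The next lemma is what allows us to dispense with bijectivity of the antipode.

\begin{lemma}\label{lem:Faithful}
Every nonzero subquotient $L_1/L_2$ of $H$ in $\cH$ is a faithful right $A$-module.
\end{lemma}

\begin{proof}
Let $K$ be its annihilator, a proper ideal of $A$, and let $k\in K$. Then $\widetilde L_1(k\ot1)\subseteq\widetilde H\cap(L_2\ot H)=\widetilde L_2$, and $\widetilde L_1\Delta(k)\subseteq\widetilde L_2$ by Lemma~\ref{lem:Key}(iii). By~\eqref{eq:G1} these inclusions give
\[
k_1\ot S(k_2)\in K\ot A,\qquad k_{11}\ot S(k_{12})ck_2\in K\ot A\quad(c\in A).
\]
The first relation yields $\varepsilon(k)\beta\in K$, so $\varepsilon(K)=0$ by~\eqref{eq:Full}. Applying $\varepsilon\ot\id$ to it then yields $S(K)=0$. The second relation now gives $S^2(k_{11})\ot S(k_{12})ck_2=0$ for all $c$. Expanding the first leg in a basis, we see that $c$ may be allowed to depend linearly on that leg. Therefore, for every $a\in A$,
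\[
0=S(k_{12})S(\alpha)S^2(k_{11})\,a\,k_2=S\bigl(S(k_{11})\alpha k_{12}\bigr)\,a\,k_2=S(\alpha)ak.
\]
By~\eqref{eq:Full}, $k=0$.
\end{proof}

\subsection{The projectivity theorem}

\begin{proposition}\label{prop:Simple}
Every simple subquotient $L=L_1/L_2$ of $H$ in $\cH$ is a finitely generated projective right $A$-module, and $L\neq LA^+$.
\end{proposition}

\begin{proof}
The subobject generated by an element of $L_1\setminus L_2$ maps onto $L$. By Lemma~\ref{lem:Key}(i) there is thus a finite-dimensional $X_0\subseteq L_1$ with $L_1=X_0A+L_2$. Choose finite-dimensional $X,Y\subseteq L_1$ such that
\[
\Gamma(X_0\ot A)\subseteq F_X\subseteq\Gamma(Y\ot A).
\]
Regard $Y\ot A$ as a bimodule as in Lemma~\ref{lem:Cramer}, and let $\mu\colon Y\ot A\to L$ be induced by multiplication. For $z\in F_X$ and $b\in A$, the element $\mu(b\,\Gamma^{-1}z)$ is the class of $\phi_b(z)$.

Apply Lemma~\ref{lem:Cramer}(i) to the sub-bimodule $P=\{v\in Y\ot A\mid\mu(Av)=0\}$, obtaining $d$ and $g$. By Lemma~\ref{lem:Faithful}, $X_0Ad\not\subseteq L_2$. Replacing $(d,g)$ by $(ad,ag)$ for a suitable $a\in A$, we may assume that $X_0d\not\subseteq L_2$.

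Let $f_1,\dots,f_s\colon F_X\to L$ be induced by the morphisms that Lemma~\ref{lem:Key}(ii) provides for $L_1$, and put $G=F_X/\bigcap_i\ker f_i$. This object embeds in $L^s$, so it is semisimple. If $z\in\bigcap_i\ker f_i$, then $\mu(b\,\Gamma^{-1}z)=0$ for every $b$, whence $\Gamma^{-1}z\in P$ and $g\Gamma^{-1}z=0$. Therefore $g\Gamma^{-1}$ descends to a right $A$-linear map $G\to Y\ot A$, and
\[
G\longrightarrow L,\qquad z\longmapsto\mu(g\Gamma^{-1}z)=\mu(d\,\Gamma^{-1}z),
\]
has finite rank. This map is induced by $\phi_d$. So it belongs to $\sum_iAf_i$, and it is nonzero because $X_0d\not\subseteq L_2$.

By Lemma~\ref{lem:Costable}(ii) some nonzero morphism $G\to L$ has finite rank. It is a split epimorphism, since $G$ is semisimple and $L$ is simple. Hence $\id_L$ has finite rank, which means that $L$ is finitely generated and projective. Lemma~\ref{lem:Costable}(iii) gives $L\neq LA^+$.
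\end{proof}

\begin{theorem}\label{thm:A}
Let $A$ be a normal quasi-Hopf subalgebra of a quasi-Hopf algebra $H$. Then:
\begin{enumerate}
\item Every subquotient $M$ in $\cH$ of a direct sum of copies of $H$ is a projective right $A$-module, and $M=MA^+$ only if $M=0$.
\item Both as a left and as a right $A$-module, $H$ is the direct sum of $A$ and a projective module. In particular, $H$ is left and right faithfully flat over $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M\subseteq H$ be a nonzero subobject that is finitely generated as a right module. It has a maximal proper subobject $M'$. By Proposition~\ref{prop:Simple}, $M\cong M'\oplus M/M'$ as right modules, so $M'$ is finitely generated and $\dim M'/M'A^+<\dim M/MA^+<\infty$. By induction $M$ has finite length in $\cH$.

By Lemma~\ref{lem:Key}(i), $H$ is the sum of such subobjects. Any $M$ as in (i) is therefore the union of a continuous well-ordered chain of subobjects whose successive quotients are simple subquotients of $H$. These quotients are projective, so $M$ is their direct sum as a right module. Now (i) follows from Proposition~\ref{prop:Simple}. For (ii), apply (i) and its mirror image to $H/A$.
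\end{proof}

Put $\lambda=(\pi\ot\id)\Delta\colon H\to Q\ot H$. For a left $H$-module $U$, tensoring the isomorphism of Lemma~\ref{lem:Gamma}(ii) for $M=H$ with the left $A\ot H$-module $\kk\ot U$ gives a bijection
\begin{equation}\label{eq:Galois}
H\ot_AU\longrightarrow Q\ot U,\qquad h\ot v\longmapsto\pi(h_1)\ot h_2v.
\end{equation}
With flatness available, the descent arguments of~\cite{Tak79} carry over.

\begin{corollary}\label{cor:Descent}
Let $A\subseteq H$ be normal. Then:
\begin{enumerate}
\item For a right coideal $V\subseteq Q$ put $L_V=\lambda^{-1}(V\ot H)$. Then $\pi$ induces an isomorphism $L_V/L_VA^+\cong V$. Moreover $A=\{h\in H\mid\lambda(h)=1\ot h\}$.
\item The maps $J\mapsto JH$ and $I\mapsto I\cap A$ are inverse bijections between the invariant quasi-Hopf ideals of $A$ and the quasi-Hopf ideals of $H$ contained in $A^+H$.
\end{enumerate}
\end{corollary}

\begin{proof}
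(i) Since $\pi|_A=\varepsilon$, the map $\lambda$ is a morphism in $\cH$, and $L_V$ is the kernel of $H\to(Q/V)\ot H$. The functor $M\mapsto M/MA^+$ is exact on the objects of Theorem~\ref{thm:A}(i). It therefore sends $L_V$ to the kernel of $Q\to(Q/V)\ot Q$, which is $V$. For $V=\kk1$ it sends $L_V/A$ to zero, so $L_V=A$.

(ii) Both maps are well defined, the first by Lemma~\ref{lem:Commute}, and $JH\cap A=J$ by Theorem~\ref{thm:A}(ii). Let $I\subseteq A^+H$ be a quasi-Hopf ideal. Dividing by $(I\cap A)H$, we may assume that $I\cap A=0$ and must prove that $I=0$. Now $A$ is normal in $\bar H=H/I$, with the same quotient $Q$. By~\eqref{eq:Galois} for $H$ and for $\bar H$, the projection $H\ot_A\bar H\to\bar H\ot_A\bar H$ is bijective. As $\bar H$ is faithfully flat over $A$, we get $I=0$.
\end{proof}

\section{Normal ideals and exact sequences}\label{sec:Ideals}

We now start from an ideal and recover the subalgebra. The problem reduces to ordinary Hopf algebras, where it is solved by comparing simple comodules.

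\subsection{The adjoint coactions}

Let $\fk\subseteq H$ be a quasi-Hopf ideal containing $A_0^+$ for some quasi-Hopf subalgebra $A_0$. For a Hopf algebra this is no restriction, as one may take $A_0=\kk$. Let $\pi\colon H\to Q=H/\fk$ be the projection, and put $\lambda=(\pi\ot\id)\Delta$ and $\rho=(\id\ot\pi)\Delta$. The reassociator becomes trivial when $\pi$ is applied to any leg. Hence $Q$ is a Hopf algebra and
\begin{equation}\label{eq:Mixed}
(\Delta\ot\id)\rho=(\id\ot\rho)\Delta,\quad
(\rho\ot\id)\Delta=(\id\ot\lambda)\Delta,\quad
(\lambda\ot\id)\Delta=(\id\ot\Delta)\lambda.
\end{equation}
In particular $h_1\ot\pi(h_2)\ot h_3$ is unambiguous. The maps
\begin{align*}
\gamma(h)&=u^1h_1\beta S(h_3)u^2\ot\pi(h_2),\\
\gamma'(h)&=\pi(h_2)\ot\Phi^1\beta S(\Phi^2)S(h_1)\alpha h_3\Phi^3
\end{align*}
are mirror images of each other.

\begin{definition}[Normal ideal]\label{def:NormalIdeal}
An ideal $\fk$ as above is \emph{normal} if $\gamma(\fk)=0$ and $\gamma'(\fk)=0$. We then regard $\gamma$ and $\gamma'$ as maps defined on $Q$.
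\end{definition}

For Hopf algebras this is the usual stability under both adjoint coactions. If $A\subseteq H$ is normal, then $A^+H=HA^+$ is a normal ideal, since $\gamma(ha)=\varepsilon(a)\gamma(h)$ and $\gamma'(ah)=\varepsilon(a)\gamma'(h)$ for $a\in A$.

\begin{lemma}\label{lem:Coad}
Let $\fk$ be normal. Then:
\begin{enumerate}
\item The map $t(q\ot h)=\gamma(q)(h\ot1)$ is the unique right $H$-linear map $Q\ot H\to H\ot Q$ with $t\lambda=\rho$.
\item $(\Delta\ot\id)\gamma=(\id\ot\gamma)\gamma$ and $(\varepsilon\ot\id)\gamma=\id_Q$.
\item The conditions $\lambda(h)=1\ot h$ and $\rho(h)=h\ot1$ are equivalent, and define a normal quasi-Hopf subalgebra $H^{\co Q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the second identity of~\eqref{eq:P1}, apply $\rho$ to the first leg, and multiply the two legs lying in $H$ with $\beta$ inserted between them. As $u^1\beta u^2=1$, the result is $t\lambda(h)=\rho(h)$. Uniqueness holds because $\lambda(H)(1\ot H)\supseteq(\pi\ot\id)\Gamma(H\ot H)=Q\ot H$.

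(ii) The maps $(\Delta\ot\id)t$ and $(\id\ot t)(t\ot\id)(\id\ot\Delta)$ agree on $\lambda(H)$ by~\eqref{eq:Mixed}. Both turn right multiplication by $1\ot h$ into right multiplication by $\Delta(h)\ot1$, so they are equal. Evaluate them at $q\ot1$. The counit identity is immediate.

(iii) If $\lambda(h)=1\ot h$, then $\rho(h)=t(1\ot h)=h\ot1$, and the converse is the mirror image. The resulting subalgebra $W$ contains $A_0$, and $\Delta(W)\subseteq W\ot W$ by~\eqref{eq:Mixed}. By~\eqref{eq:Twist}, $\rho(S(h))=S(h_2)\ot S\pi(h_1)$. Hence $S(W)\subseteq W$, and for $w\in W$,
\[
\rho(h\lad w)=h_1wS(h_4)\ot\pi(h_2)S\pi(h_3)=(h\lad w)\ot1.
\]
Together with its mirror image, this proves normality.
\end{proof}

\subsection{Normal Hopf ideals with trivial coinvariants}

In this subsection $H$ is an ordinary Hopf algebra and $\fk$ is a normal Hopf ideal. We write $\bar h=\pi(h)$ and identify $Q^*$ with the annihilator of $\fk$ in $H^*$. Put $Z=\{c\in H\mid c\rad\fk=0\}$, so that $c\rad q$ is defined for $c\in Z$ and $q\in Q$.

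\begin{lemma}\label{lem:Z}
We have $\gamma'(Q)\subseteq Q\ot Z$ and $\gamma(Q)\subseteq Z\ot Q$.
\end{lemma}

\begin{proof}
For $k,h\in H$, the antipode axioms give
\[
\gamma'(kh_1)\cdot(S\ot\id)\gamma'(h_2)=\bar k_2\ot\bigl((S(k_1)k_3)\rad h\bigr).
\]
The left side vanishes for $h\in\fk$, which proves the first inclusion. By the mirror image, $\fk\lad c=0$ whenever $c=(\id\ot\xi)\gamma(q)$ with $\xi\in Q^*$. Now $c\rad h=(S(h_2)\lad c)\,S(h_1)h_3$. For $h\in\fk$ this vanishes, since $h_2\ot S(h_1)h_3\in\fk\ot H$.
\end{proof}

A \emph{$Q$-Hopf module} is a right $H$-module and right $Q$-comodule in which $(mh)_0\ot(mh)_1=m_0h_1\ot m_1\bar h_2$. Each linear map $f\colon Q\to H$ acts on it by $b_f(m)=m_0f(m_1)$.

\begin{lemma}\label{lem:Coinv}
Every simple $Q$-Hopf module $L$ has a nonzero coinvariant element, and so is a quotient of $H$.
\end{lemma}

\begin{proof}
Make $L\ot Q$ a $Q$-Hopf module by $(m\ot q)h=mh_1\ot q\bar h_2$ and the coaction $\id\ot\Delta$. Let $C$ be the sum of its subobjects isomorphic to $L$. It is nonzero, since the coaction embeds $L$ in $L\ot Q$. It suffices to find a nonzero coinvariant element of $C$.

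We first show that $C$ is stable under $m\ot q\mapsto m\ot\xi(q_1)q_2$ for $\xi\in Q^*$. For $c\in Z$, the map $r_c(m\ot q)=m(c\rad q_1)\ot q_2$ is an endomorphism of the Hopf module $L\ot Q$, so it preserves $C$. Let $k$ range over a finite-dimensional subcoalgebra of $H$. By Lemma~\ref{lem:Z} we may write $k_1\xi(k_2)S(k_3)=\sum_i\xi_i(k)c_i$, a finite sum with $\xi_i\in Q^*$ and $c_i\in Z$. Put $f_i=(\xi_i\ot\id)\gamma'$. Then $b_{f_i}(m\ot\bar k)=mS(k_1)\xi_i(k_2)k_3\ot\bar k_4$, and therefore
\[
\sum_ir_{c_i}b_{f_i}(m\ot\bar k)=\sum_imS(k_1)\xi_i(k_2)c_ik_3\ot\bar k_4=m\ot\xi(k_1)\bar k_2.
\]
This proves the claim. Thus $C$ is a sub-bicomodule for the two regular coactions on the factor $Q$.

The smallest subspace $E\subseteq Q$ with $C\subseteq L\ot E$ is then a nonzero subcoalgebra. For $z\in C$ and $h\in H$,
\[
z\,(1\ot S(\bar h))=(z\cdot S(h_1))(h_2\ot1)\in L\ot E,
\]
where the dot denotes the Hopf module action. Hence $E\,S(Q)\subseteq E$, and $\varepsilon(e)1=e_1S(e_2)$ shows that $1\in E$. So there is a finite-dimensional sub-bicomodule $C_0\subseteq C$ whose corresponding subcoalgebra $E_0$ contains $1$. Choose a finite-dimensional $Y\subseteq L$ with $C_0\subseteq Y\ot E_0$.

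The annihilator $P\subseteq Y^*\ot E_0^*$ of $C_0$ is an $E_0^*$-sub-bimodule. Let $\chi\colon E_0^*\to\kk$ be evaluation at $1$. If $C_0\cap(Y\ot1)=0$, then $(\id\ot\chi)(P)=Y^*$, and Lemma~\ref{lem:Cramer}(ii) gives $0\neq d\in E_0^*$ with $(\id\ot d)(C_0)=0$. This contradicts the minimality of $E_0$. Hence $C_0\cap(Y\ot1)\neq0$.
\end{proof}

\begin{proposition}\label{prop:Trivial}
If $H^{\co Q}=\kk$, then $\fk=0$.
\end{proposition}

\begin{proof}
Extending scalars, we may assume that $\kk$ is algebraically closed. Every $Q$-colinear map $f\colon X\to X'$ between right $H$-comodules is $H$-colinear. Indeed, the second leg of $f(x_0)_0\ot f(x_0)_1S(x_1)$ is coinvariant, so this element equals $f(x)\ot1$.

We claim that a simple $H$-comodule $X$ is simple over $Q$. Let $R\subseteq\End(X)$ be the finite-dimensional algebra of operators $r_\xi(x)=x_0\xi(x_1)$, $\xi\in Q^*$. The operators $b_f$ on $H$ form a subalgebra $B\subseteq\End(H)$, and the $B$-submodules of $H$ are its $Q$-Hopf submodules. Left multiplication by $c\in Z$ belongs to $B$, since $ch=h_1(c\rad\bar h_2)$. Consider the operator $U(x\ot h)=x_0\ot x_1h$ on $X\ot H$, whose inverse is $x\ot h\mapsto x_0\ot S(x_1)h$. We have
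\begin{align*}
U^{-1}(r_\xi\ot1)U(x\ot h)&=x_0\ot S(x_1)\xi(x_2)x_3h,\\
U(r_\xi\ot1)U^{-1}(x\ot h)&=x_0\ot x_1\xi(x_2)S(x_3)h,\\
U^{-1}(1\ot b_f)U(x\ot h)&=x_0\ot h_1f(\bar x_1\bar h_2),\\
U(1\ot b_f)U^{-1}(x\ot h)&=x_0\ot x_1S(x_3)h_1f(S(\bar x_2)\bar h_2).
\end{align*}
By normality and Lemma~\ref{lem:Z}, each right-hand side has the form $x_0\ot b(\bar x_1)(h)$ for a linear map $b\colon Q\to B$. So all four operators lie in $R\ot B$, and $\theta(s)=UsU^{-1}$ is an automorphism of $R\ot B$.

Regard every $R\ot B$-module as an $R$-module through $r\mapsto\theta(r\ot1)$. With this structure $X\ot H$ is a direct sum of copies of $X$, by means of $U$. Moreover every simple $R\ot B$-module is semisimple over $R$, because it is killed by the nilpotent ideal $\theta(\operatorname{rad}(R)\ot B)$.

Let $V$ be a simple $R$-submodule and $V'$ a simple quotient $R$-module of $X$. The coaction $x\mapsto U(x\ot1)$ induces an $R$-linear map $X\to V'\ot H$. This map is nonzero and $H$-colinear for the coaction on the second factor, hence injective. Choose a primitive idempotent $e\in R$ with $eV\neq0$, and let $y\in V'\ot H$ be the image of a nonzero element of $eV$. Since $R$ maps onto $\End(V')$, a simple quotient of the cyclic module $(R\ot B)y$ has the form $V'\ot L$, where $L$ is a simple subquotient of the $Q$-Hopf module $H$. The $R$-module $V'\ot L$ is semisimple and is not killed by $e$, so it maps onto $V$. By Lemma~\ref{lem:Coinv}, $V'\ot L$ is a quotient of $X\ot H$. Hence $V$ is a quotient of a direct sum of copies of $X$, and so of $X$. Thus $V$ is the image of a $Q$-colinear endomorphism of $X$. That endomorphism is $H$-colinear, whence $V=X$, as claimed.

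Finally, $\fk$ is a right $Q$-subcomodule of $H$. Suppose it contains a simple $Q$-subcomodule $V$. Then $V$ is a composition factor over $Q$ of a finite-dimensional $H$-comodule, so by the claim it is isomorphic to a simple $H$-comodule $X$. The embedding $X\to H$ is $H$-colinear, and $V$ is therefore a right coideal of $H$. As $\varepsilon(V)=0$, this forces $V=0$, a contradiction.
\end{proof}

\subsection{The correspondence theorem}

\begin{theorem}\label{thm:B}
For every quasi-Hopf algebra $H$, the maps
\[
A\longmapsto A^+H\qquad\text{and}\qquad\fk\longmapsto H^{\co H/\fk}
\]
are inverse bijections between the normal quasi-Hopf subalgebras and the normal quasi-Hopf ideals of $H$.
\end{theorem}

\begin{proof}
We have seen that both maps are well defined, and Corollary~\ref{cor:Descent}(i) recovers $A$ from $A^+H$. Conversely, let $\fk$ be normal, $Q=H/\fk$ and $W=H^{\co Q}$. Then $W^+H\subseteq\fk$, and $\fk/W^+H$ is a normal Hopf ideal of the Hopf algebra $Q'=H/W^+H$. Apply Corollary~\ref{cor:Descent}(i) to $W\subseteq H$ and $V=Q'^{\,\co Q}$. Since $V$ maps to $\kk1$ in $Q$, we have $L_V\subseteq W$. The image $V$ of $L_V$ in $Q'$ is therefore $\kk1$, and Proposition~\ref{prop:Trivial} gives $\fk=W^+H$.
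\end{proof}

\section{General classification via retractions}\label{sec:Class}

From now on $A\subseteq H$ is a normal quasi-Hopf subalgebra, $\pi\colon H\to Q=H/A^+H$ is the projection, and $\gamma,\gamma'$ are the associated coactions on $Q$.

\subsection{The normalizer of a Hopf ideal}

For a Hopf ideal $\fn\subseteq Q$, let $C_\fn\subseteq H$ be the span of the elements
\[
(\id\ot\xi)\gamma(q),\quad(\xi\ot\id)\gamma'(q)\qquad(q\in\fn,\ \xi\in Q^*,\ \xi(\fn)=0),
\]
and let $E_\fn$ be the ideal generated by $\sum_{i\geq0}S^i(C_\fn)$.

\begin{lemma}\label{lem:Normalizer}
The ideal $E_\fn$ is a quasi-Hopf ideal contained in $\pi^{-1}(\fn)$. For a quasi-Hopf ideal $I\subseteq\pi^{-1}(\fn)$, the ideal $\pi^{-1}(\fn)/I$ is normal in $H/I$ if and only if $E_\fn\subseteq I$.
\end{lemma}

\begin{proof}
Extend a basis of $\fn$ to a basis $(q_i)$ of $Q$, and write $\gamma(q_i)=\sum_jc_{ij}\ot q_j$. By Lemma~\ref{lem:Coad}(ii), $\Delta(c_{ik})=\sum_jc_{ij}\ot c_{jk}$, and $\varepsilon(c_{ik})=0$ for $i\neq k$. So the $c_{ik}$ with $q_i\in\fn$ and $q_k\notin\fn$ span a coideal. With the mirror image, this shows that $C_\fn$ is a coideal, and~\eqref{eq:Twist} shows that $E_\fn$ is a quasi-Hopf ideal.

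The two maps of Definition~\ref{def:NormalIdeal} for $H/I\to Q/\fn$ are induced by $\gamma$ and $\gamma'$. They vanish on $\pi^{-1}(\fn)/I$ exactly when $C_\fn\subseteq I$, that is, when $E_\fn\subseteq I$. Taking $I=\pi^{-1}(\fn)$ gives $E_\fn\subseteq\pi^{-1}(\fn)$.
\end{proof}

For an invariant quasi-Hopf ideal $J\subseteq A$, put
\[
H_{\fn,J}=H/(E_\fn+JH),\qquad W_{\fn,J}=(H_{\fn,J})^{\co Q/\fn}.
\]
By Lemma~\ref{lem:Normalizer} and Theorem~\ref{thm:B}, $W_{\fn,J}$ is a normal quasi-Hopf subalgebra of $H_{\fn,J}$, and the associated quotient is $Q/\fn$. The inclusion of $A$ in $H$ induces a morphism $\iota\colon A/J\to W_{\fn,J}$.

\subsection{The classification theorem}

We keep the name used in~\cite[Def.~5.24]{CG26} for the graded case.

\begin{definition}[Split admissible datum]\label{def:Datum}
A \emph{split admissible datum} for $A\subseteq H$ consists of:
\begin{enumerate}
\item a Hopf ideal $\fn$ of $Q$;
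\item an invariant quasi-Hopf ideal $J$ of $A$;
\item a quasi-Hopf morphism $\tau\colon W_{\fn,J}\to A/J$ with $\tau\iota=\id$, whose kernel is invariant in $H_{\fn,J}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:C}
Let $A$ be any normal quasi-Hopf subalgebra of a quasi-Hopf algebra $H$. Sending $(\fn,J,\tau)$ to the inverse image $I\subseteq H$ of $\ker(\tau)H_{\fn,J}$ gives a bijection from the split admissible data onto the quasi-Hopf ideals of $H$. The datum is recovered as follows: $\fn=\pi(I)$, $J=I\cap A$, and $\tau$ is the restriction of $H_{\fn,J}\to H/I$ to $W_{\fn,J}$.
\end{theorem}

\begin{proof}
For a quasi-Hopf ideal $I$, the image $\pi(I)$ is a Hopf ideal and $I\cap A$ is an invariant quasi-Hopf ideal. We may therefore fix $(\fn,J)$ and describe the ideals with these two invariants. Write $\fk=\pi^{-1}(\fn)$, $H'=H_{\fn,J}$ and $W=W_{\fn,J}$.

For any quasi-Hopf ideal $I$, the image $A_I$ of $A$ in $H/I$ is normal, and the corresponding normal ideal is $(A^+H+I)/I$. If $\pi(I)=\fn$ and $I\cap A=J$, this ideal is $\fk/I$, and Lemma~\ref{lem:Normalizer} gives
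\begin{equation}\label{eq:Between}
E_\fn+JH\subseteq I\subseteq\fk.
\end{equation}

The image of $\fk$ in $H'$ is $W^+H'$. By Corollary~\ref{cor:Descent}(ii) for $W\subseteq H'$, the quasi-Hopf ideals satisfying~\eqref{eq:Between} correspond bijectively to the invariant quasi-Hopf ideals $K$ of $W$, with $I$ the inverse image of $KH'$. For such an $I$, the image of $W$ in $H/I$ is $W/K$. It is a normal subalgebra, and its normal ideal is $\fk/I$.

By Theorem~\ref{thm:B} for $H/I$, we have $\pi(I)=\fn$ if and only if $A_I=W/K$, that is, if and only if $A/J\to W/K$ is surjective. Also $I\cap A=J$ if and only if this map is injective. The ideals over $(\fn,J)$ thus correspond to those $K$ for which $A/J\to W/K$ is an isomorphism. Each such $K$ is the kernel of exactly one retraction, namely $W\to W/K\cong A/J$, and every $\tau$ as in Definition~\ref{def:Datum}(iii) arises in this way.
\end{proof}

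\section{The character form}\label{sec:Char}

Fix a split admissible datum $(\fn,J,\tau)$. Write $\bar A=A/J$, $H'=H_{\fn,J}$ and $W=W_{\fn,J}$. Since $\iota$ is injective, $\bar A$ is a normal subalgebra of $W$. Let $\nu\colon W\to N=W/\bar A^+W$ be the projection.

\begin{proposition}\label{prop:Split}
The map $\Omega=(\nu\ot\tau)\Delta\colon W\to N\ot\bar A$ is an isomorphism of algebras.
\end{proposition}

\begin{proof}
It is an algebra morphism. It is also the bijection~\eqref{eq:Galois} for $\bar A\subseteq W$ and $U=\bar A$, on which $W$ acts through $\tau$.
\end{proof}

Suppose now that $\pi$ is \emph{cocentral}, that is, $\rho$ is the flip of $\lambda$. Then $Q$ is cocommutative. By uniqueness in Lemma~\ref{lem:Coad}(i), $t$ is the flip, so $\gamma(q)=1\ot q$, and likewise $\gamma'(q)=q\ot1$. Hence $E_\fn=0$ and $H'=H/JH$. Every Hopf ideal of $Q$ is normal, and $W=L_V$ in $H'$ for the normal Hopf subalgebra $V=Q^{\co Q/\fn}$. Corollary~\ref{cor:Descent}(i) identifies $N$ with $V$, and $\nu$ with the restriction of $\pi\colon H'\to Q$.

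\begin{definition}[Equivariant character]
An \emph{equivariant character} is an algebra morphism $\chi$ from $N$ to the center of $\bar A$ that commutes with $\Delta$, $\varepsilon$ and $S$ and satisfies
\begin{equation}\label{eq:Equiv}
h\,\chi(n)=\chi(\pi(h_1)\lad n)\,h_2\qquad(h\in H',\ n\in N).
\end{equation}
\end{definition}

Since $Q$ is cocommutative, its adjoint action is compatible with the coproduct and antipode of $N$. The equivariant characters therefore form an abelian group under convolution, the inverse of $\chi$ being $\chi S$.

\begin{theorem}\label{thm:Char}
Assume that $\pi$ is cocentral, and put $j(n)=\Omega^{-1}(n\ot1)$. Then:
\begin{enumerate}
\item $\Omega\colon W\to N\ot\bar A$ is an isomorphism of quasi-Hopf algebras.
\item Sending $\chi$ to the inverse image in $H$ of the ideal $\langle j(n)-\chi(n)\mid n\in N\rangle$ of $H'$ gives a bijection from the equivariant characters onto the quasi-Hopf ideals $I$ with $\pi(I)=\fn$ and $I\cap A=J$. These ideals thus form a torsor under the group of equivariant characters.
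\end{enumerate}
\end{theorem}

\begin{proof}
(i) By cocentrality, \eqref{eq:Mixed} and~\eqref{eq:Twist}, the algebra morphism $\lambda\colon H'\to Q\ot H'$ commutes with coproducts and antipodes. It sends $a\in\bar A$ to $1\ot a$, so it is a quasi-Hopf morphism. Hence so is $\Omega$, and Proposition~\ref{prop:Split} applies.

(ii) Let $I$ be any ideal over $(\fn,J)$, with projection $\sigma\colon H'\to H/I$. The kernel of the quasi-Hopf morphism $\Sigma_I=(\id\ot\sigma)\lambda$ lies in $\bar A^+H'$ and meets $\bar A$ trivially. So $\Sigma_I$ is injective, by Corollary~\ref{cor:Descent}(ii). For the ideal $I$ given by $\tau$ we have $\Sigma_I(j(n))=n\ot1$, and comparing images under $\Sigma_I$ gives
\begin{equation}\label{eq:j}
h\,j(n)=j(\pi(h_1)\lad n)\,h_2.
\end{equation}

By (i), the quasi-Hopf retractions of $W$ onto $\bar A$ are the maps $j(n)a\mapsto\chi(n)a$, where $\chi$ satisfies all the conditions on a character except perhaps~\eqref{eq:Equiv}. The kernel of such a map is $K=\sum_n(j(n)-\chi(n))\bar A$. By Theorem~\ref{thm:C} it remains to show that $K$ is invariant exactly when~\eqref{eq:Equiv} holds.

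If~\eqref{eq:Equiv} holds, then~\eqref{eq:j} gives $H'K\subseteq KH'$, so $KH'$ is a two-sided ideal. By Theorem~\ref{thm:A}(ii), $K=KH'\cap W$, which is invariant. Conversely, let $K$ be invariant, with corresponding ideal $I$, and let $y(h,n)$ be the difference of the two sides of~\eqref{eq:Equiv}. By~\eqref{eq:j}, every $y(h,n)$ vanishes in $H/I$. Since $\rho(y(h,n))=y(h_1,n)\ot\pi(h_2)$ and $\lambda$ is the flip of $\rho$, we get $\Sigma_I(y(h,n))=0$. Hence $y(h,n)=0$.
\end{proof}

\section{Applications and examples}\label{sec:Apps}

\subsection{Exact sequences of Hopf algebras}

Takeuchi proved that if a Hopf algebra $H$ is left faithfully flat over a right coideal subalgebra $A$, then $H$ is left faithfully coflat over $H/HA^+$~\cite[Thm.~1]{Tak79}. This result and its mirror image, together with Theorems~\ref{thm:A} and~\ref{thm:B}, give the following.

\begin{corollary}
Let $H$ be any Hopf algebra. Every normal Hopf subalgebra $A$, and every quotient $Q$ by a normal Hopf ideal, belongs to a sequence $A\hookrightarrow H\twoheadrightarrow Q$ with $Q=H/A^+H$ and $A=H^{\co Q}$. Moreover, $H$ is faithfully flat over $A$ and faithfully coflat over $Q$, on both sides.
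\end{corollary}

\subsection{Graded quasi-Hopf algebras}

Let $H=\bigoplus_{g\in G}H_g$ be faithfully graded in the sense of~\cite[Def.~2.4]{CG26}. Since $\Delta(H_g)\subseteq H_g\ot H_g$ and $S(H_g)\subseteq H_{g^{-1}}$, the subalgebra $A=H_e$ is normal. The grading is strong~\cite[Prop.~2.7]{CG26}, so every $x\in H_g\cap\ker\varepsilon$ lies in $H_gH_{g^{-1}}x\subseteq H_gA^+$. Thus $Q=\kk[G]$, and $\pi$ is the grading map, which is cocentral. A Hopf ideal $\fn$ corresponds to a normal subgroup $G_0\unlhd G$, and $W_{\fn,J}=\bigoplus_{g\in G_0}H_g/JH_g$. By Lemma~\ref{lem:Commute} and Theorem~\ref{thm:A}(ii), an ideal $J$ of a normal subalgebra is invariant if and only if $JH=HJ$, which is the notion of invariance in~\cite{CG26}. Theorems~\ref{thm:C} and~\ref{thm:Char} therefore contain~\cite[Thm.~5.26, Cor.~5.23, Thm.~6.9]{CG26}.

\subsection{The normalizer is necessary}

In the graded case an ideal $I$ is determined by $\fn=\pi(I)$ and the intersection of $I$ with the coinvariants of $H\to Q/\fn$~\cite[Thm.~4.8]{CG26}. This fails for general extensions, even commutative ones.

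\begin{example}\label{ex:Normalizer}
Over $\mathbb C$, let $K=\mathrm{SL}_2\times\mathrm{SL}_2$, $H=\mathcal O(K\times\mathbb G_m)$ and $A=\mathcal O(\mathbb G_m)$, so that $Q=\mathcal O(K)$. Let $U\subseteq\mathrm{SL}_2$ be the upper unitriangular subgroup and $d(t)=\operatorname{diag}(t,t^{-1})$. Let $K_0\subseteq K$ be generated by $U\times U$ and the elements $(d(t),d(t))$, and let $\fn$ be its ideal. The algebra $\mathcal O(K)^{U\times U}$ is the polynomial ring on the entries of the two first columns, and $(d(t),d(t))$ multiplies each of them by $t$. Hence $\mathcal O(K)^{K_0}=\mathbb C$, and the coinvariants of $H\to Q/\fn$ are just $A$.

For $m\in\mathbb Z$, the closed subgroups
\[
\bigl\{\bigl(k\cdot(d(t^m),1),\,t\bigr)\bigm|k\in K_0,\ t\in\mathbb G_m\bigr\}\subseteq K\times\mathbb G_m
\]
are pairwise distinct, meet $K$ in $K_0$, and project onto $\mathbb G_m$. Their ideals $I_m$ all satisfy $\pi(I_m)=\fn$ and $I_m\cap A=0$, so coinvariants in $H$ do not separate them. On the other hand $H/E_\fn$ is the coordinate ring of the normalizer of $K_0$, and $W_{\fn,0}=\mathcal O(N_K(K_0)/K_0)\ot A$. The retraction attached to $I_m$ by Theorem~\ref{thm:C} is given by the cocharacter $t\mapsto(d(t^m),1)K_0$, which determines $m$.
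\end{example}

\end{document}
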